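\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Ent}{\mathbf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\EE}{\mathcal E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Sum-ratio and sum-product estimates via heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite set of non-zero complex numbers. We prove that
$$|A+A|\,|A/A|\ge |A|^{3-o(1)}.$$
The exponent is best possible, and it raises the sum-ratio exponent from slightly above $4/3$ to $3/2$. For real sets we deduce the sum-product exponent $35/26$. The same method gives $|A(A+A)|\ge |A|^{2-o(1)}$. It also shows that $n$ points in the real plane determine $n^{1-o(1)}$ dot products, and $n^{1-o(1)}$ distances in the $l_p$ norm for every integer $p\ge2$.
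\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a finite set of numbers. The work of Erd\H os and Szemer\'edi \cite{ESz} started the study of the following principle.

\medskip
\centerline{\it A set with few sums has many products and many ratios. $(\ast)$}
\medskip

For real sets, Elekes \cite{El} proved $|A+A||AA|\gg|A|^{5/2}$ and Solymosi \cite{So} proved $|A+A|^2|AA|\ge|A|^{4-o(1)}$. Both bounds also hold with $A/A$ in place of $AA$. The second gives $\max\{|A+A|,|AA|\}\ge|A|^{4/3-o(1)}$. Konyagin and Shkredov \cite{KS} went beyond $4/3$, and several refinements followed (see, e.g., \cite{RS}). The largest exponent we know of is $135/101<1.337$, in the preprint \cite{ZWZ}. The conjectured exponent $2$ is false for real sets \cite{BSSZ}.

Over finite fields, Vu \cite{Vu} derived a polynomial form of $(\ast)$ and a bound on polynomial distances from one lemma about the level sets of a polynomial. We follow this plan in characteristic zero, where several of the resulting exponents are optimal.

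\medskip
{\bf Example.} If $A=\{1,\dots,n\}$, then $|A+A|<2n$. If $A=\{2,4,\dots,2^n\}$, then $|A/A|<2n$. In both cases $|A+A||A/A|<2n^3$.
\medskip

Our main result says that no set does substantially better.

\begin{theorem}\label{t:ratio}
For every $\epsilon>0$ there is $c(\epsilon)>0$ such that any $n$-element sets $A,B\subset\C\setminus\{0\}$ satisfy
$$|A+B|\,|A/B|\ge c(\epsilon)n^{3-\epsilon}.$$
In particular, $\max\{|A+A|,|A/A|\}\ge|A|^{3/2-o(1)}$.
\end{theorem}

\begin{remark}
Ruzsa's inequality $|A/A|\le|AA|^2/|A|$ (see \cite{TV}) now gives
$$|A+A|\,|AA|^2\ge|A|^{4-o(1)}.$$
This is Solymosi's bound with the two operations exchanged. Thus $|AA|\le K|A|$ implies $|A+A|\ge K^{-2}|A|^{2-o(1)}$.
\end{remark}

\begin{theorem}\label{t:product}
Every finite $A\subset\R$ satisfies $|A+A|\,|AA|\ge|A|^{35/13-o(1)}$. In particular,
$$\max\{|A+A|,|AA|\}\ge|A|^{35/26-o(1)},\qquad 35/26=1.346\dots$$
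\end{theorem}

When the two operations are composed, the exponent $2$ does hold. Write
$$\EE(n):=\exp\big(C(\log n)^{14/15}\big)=n^{o(1)},$$
where $C$ is a sufficiently large constant.

\begin{theorem}\label{t:expander}
Any non-empty finite sets $A,B\subset\C\setminus\{0\}$ satisfy
$$|A(B+B)|\ge |A||B|/\EE(|A||B|).$$
In particular, $A(A+A)$ and $AA+AA$ have at least $|A|^{2-o(1)}$ elements.
\end{theorem}

\begin{remark}
The bound for $A(A+A)$ is the conjectured one; see \cite{MRS}, where an exponent slightly above $3/2$ is obtained. By iteration, for fixed $m$ the product of $m$ copies of $A+A$ has at least $|A|^{m-o(1)}$ elements. Intervals show that these exponents are sharp.
\end{remark}

\begin{remark}
We do not prove Theorem \ref{t:ratio} with products in place of ratios. Our proofs use heights of algebraic numbers, and do not apply to subsets of $\mathbf F_q$ of size $q^c$.
\end{remark}

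Our method was motivated by OpenAI's theorem on pinned euclidean distances \cite{OA}. From there we take the strategy of passing to an extremal configuration over a number field, writing the logarithm of a distance at each place as an overlap of cells, and using the product formula to obtain equidistribution. To reach sums and ratios we must allow two different point sets carrying arbitrary multiplicative weights. We control the weights by an expansion inequality (Lemma \ref{l:expansion}) and choose them by an entropy argument (Lemma \ref{l:absorb}). No result of \cite{OA} is assumed. Theorem \ref{t:product} also uses Solymosi's sums of lines, grouped as in \cite{KS}.

\section{Distinct distances and dot products}

Guth and Katz \cite{GK} proved that $n$ points in $\R^2$ determine $\Omega(n/\log n)$ euclidean distances. Their proof depends on the group of rigid motions. Vu \cite[Section 2]{Vu} suggested that a norm such as $l_4$ should behave like $l_2$.

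\begin{question}
Do $n$ points in the plane determine $n^{1-o(1)}$ distances in the $l_p$ norm?
\end{question}

For integers $p\ge3$, the best published exponent we know of is $6/7-o(1)$ \cite{AlQ}, improving on \cite{Ga}. As in \cite{Vu}, a polynomial is \emph{non-degenerate} if it is not a polynomial in one linear form. Distances defined by a general non-degenerate polynomial were treated in \cite{QH}, with exponent $2/3$.

\begin{theorem}\label{t:dist}
Let $P\in\C[x_1,x_2]$ be a non-degenerate homogeneous polynomial of degree $d$, and let $A,B\subset\C^2$ have $n$ points each. Unless $P$ vanishes on all of $A-B$,
$$|P(A-B)|\ge n/\EE(n),$$
where the constant in $\EE$ depends only on $d$.
\end{theorem}

\begin{corollary}\label{c:lp}
For every integer $p\ge2$, any $n$ points in $\R^2$ determine at least $n^{1-o(1)}$ distinct $l_p$ distances.
\end{corollary}

\begin{remark}
Homogeneity cannot be dropped. The polynomial $x_2-x_1^2$ takes $O(m^2)$ values on the differences of an $m\times m^2$ grid.
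\end{remark}

For dot products the conjectured exponent is also $1$, while the earlier bounds are slightly above $2/3$ (see \cite{HRS}).

\begin{theorem}\label{t:dot}
Let $A,B\subset\C^2$ have $n$ points each. The numbers $a_1b_1+a_2b_2$, with $a\in A$ and $b\in B$, either all vanish or take at least $n/\EE(n)$ values.
\end{theorem}

\section{Rich systems and expansion}\label{s:rich}

\begin{definition}\label{d:system}
Let $e\in\{1,2\}$. Let $f_1,\dots,f_d$ be non-zero linear forms on $\C^e$ which span the dual space, and put $P=f_1\cdots f_d$. A \emph{system} of degree $d$ is a pair of non-empty finite sets $X,Y$ in which each element $a$ carries a position $z_a\in\C^e$ and a weight $g_a\in\C^*$, such that
$$D(x,y):=g_xg_yP(z_x-z_y)\ne0\qquad(x\in X,\ y\in Y).$$
If $e=2$ we require all weights to be $1$. Different elements may carry the same data. We write $f_j(a)$ for $f_j(z_a)$.

A \emph{block} for $x$ is a subset of $Y$ on which $D(x,\cdot)$ is constant and no $f_j$ takes a value more than $d$ times. Blocks for $y$ are the subsets of $X$ defined in the same way. Suppose that we have a partition of $Y$ into blocks for each $x$, and a partition of $X$ into blocks for each $y$. A pair $(x,y)$ then determines two blocks, $Y(x,y)\ni y$ and $X(x,y)\ni x$. The system is \emph{$(k,\eta)$-rich} if the partitions can be chosen so that both blocks have at least $k$ elements for all but $\eta|X||Y|$ pairs.
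\end{definition}

All our results follow from the next theorem.

\begin{theorem}\label{t:key}
For every $d$ there are $\eta_d,C_d>0$ such that every $(k,\eta_d)$-rich system of degree $d$ satisfies
$$\log k\le C_d\big(\log(|X||Y|)\big)^{14/15}.$$
\end{theorem}

We prepare the proof in this section and the next, and finish it in Section \ref{s:last}. In these three sections implied constants depend only on $d$, and we assume that the theorem fails. So there is a sequence of $(k,o(1))$-rich systems $X_0,Y_0$ with
$$t:=(\log k)^{1/14}\to\infty,\qquad \log(|X_0||Y_0|)=o(t^{15}).$$

We may assume that all data lie in a number field $F$, which varies with the system. Indeed, take the $\Q$-algebra generated by the data. Adjoin the inverses of the weights, of all non-zero differences $f_j(a)-f_j(b)$, and of a non-zero $e\times e$ minor of the forms. A homomorphism from this algebra to $\overline\Q$ preserves the hypotheses. By splitting blocks, we may also assume that every block has fewer than $2k$ elements.

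For non-empty $X\subset X_0$ and $Y\subset Y_0$, intersect the blocks with $X$ and $Y$, and let $\rho(X,Y)$ be the mean over $X\times Y$ of
$$r(x,y):=\log|X(x,y)|+\log|Y(x,y)|.$$
\emph{From now on $X,Y$ maximize $\rho(X,Y)-t^{-1}\log(|X||Y|)$.} Put $\rho=\rho(X,Y)$. Comparison with $X_0,Y_0$ gives $\rho=(2-o(1))\log k$.

Let $\mu,\nu$ be the uniform measures on $X,Y$, and let $x,y$ be independent with these laws. Let $\beta,\beta'$ be the uniform measures on $Y(x,y)$ and $X(x,y)$ respectively. Given $x$ and $Y(x,y)$, the law of $y$ is $\beta$; hence $\E(\beta\mid x)=\nu$. Passing to subsets $X'\subset X$, $Y'\subset Y$ adds $\log\beta(Y')+\log\beta'(X')$ to $r$. So maximality says that
\begin{equation}\label{e:max}
\frac{\mu(X')\nu(Y')}{t}\log\frac1{\mu(X')\nu(Y')}
\le\E\,\one_{X'}(x)\one_{Y'}(y)\Big(\rho-r+\log\frac1{\beta(Y')}+\log\frac1{\beta'(X')}\Big).
\end{equation}
Let $R$ be the event $|Y(x,y)|\ge\sqrt k$. The next three lemmas also hold with $X$ and $Y$ exchanged.

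\begin{lemma}\label{l:degree}
For every value of $x$ and of $y$, we have $\E(r\mid x)\ge\rho-1$ and $\E(r\mid y)\ge\rho-1$. Moreover $\Pb(R\mid x)$ and $\Pb(R\mid y)$ are $1-o(1)$, uniformly.
\end{lemma}

\begin{proof}
We have $m\log m-(m-1)\log(m-1)\le\log m+1$. So deleting $x$ from $X$ lowers the sum of $r$ by at most $|Y|(\E(r\mid x)+1)$. By maximality the mean does not increase. This gives the first inequality, and the second is symmetric. For the last claim, note that $r\le2\log2k$ always, and $r\le\frac32\log2k$ outside $R$.
\end{proof}

\begin{lemma}\label{l:spread}
The zero set of a non-zero polynomial of degree $O(1)$ on $\C^e$ contains $z_y$ with probability $O(k^{-1/2})$.
\end{lemma}

\begin{proof}
Suppose that $Z\subset Y$ meets each block for $x$ in $O(1)$ elements, for all $x$ outside an exceptional set of measure $o(1)$. By Lemma \ref{l:degree},
$$(1-o(1))\nu(Z)\le\Pb(y\in Z,\ R,\ x\text{ not exceptional})\ll k^{-1/2}.$$
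This applies to the level sets of each $f_j$, in $Y$ and likewise in $X$. It settles the case $e=1$.

Let $e=2$ and consider an irreducible curve of bounded degree. Some $f_j$ is non-constant on it, and so omits only $O(1)$ values there. Call $x$ exceptional if $f_j(x)$ is one of these. For other $x$, the polynomial $P(z_x-\cdot)$ has a zero on the curve. By B\'ezout's theorem it takes each non-zero value $O(1)$ times on the curve, so the same bound applies.
\end{proof}

Our first main lemma says that the blocks define an expander on $Y$.

\begin{lemma}[Expansion lemma]\label{l:expansion}
Given $(x,y)$, draw $y'$ from $\beta$. If $G:Y\to\R$ has median zero, then
$$\E|G(y)|\le16t^2\,\E|G(y)-G(y')|.$$
\end{lemma}

\begin{proof}
Let $S\subset Y$ with $0<s=\nu(S)\le1/2$, and let $H_2$ be the binary entropy function. Adding \eqref{e:max} for $(X,S)$ and $(X,Y\setminus S)$ gives $H_2(s)/t\le\E H_2(\beta(S))$. Write $\E\min\{\beta(S),1-\beta(S)\}=as$, so that $a\le1$. By concavity,
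$$H_2(s)/t\le H_2(as)\le as\big(1+\log(1/as)\big)\le4\sqrt a\,H_2(s).$$
Therefore
$$\E|\one_S(y)-\one_S(y')|=2\E\,\beta(S)(1-\beta(S))\ge as\ge s/(16t^2).$$
Integrate this over the sets $\{G>u\}$ and $\{G<-u\}$, $u>0$.
\end{proof}

\section{Heights and cells}

For a place $v$ of $F$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value. We write $\int\cdots dv$ for the sum over places with weights $[F_v:\Q_v]/[F:\Q]$. The archimedean places have total weight $1$. For $c\in F^*$, the product formula and the Weil height (see \cite{BG}) are
$$\int\log|c|_v\,dv=0,\qquad h(c)=\frac12\int\big|\log|c|_v\big|\,dv.$$
Let $\|\cdot\|_v$ be the euclidean norm on $F^2$ if $v$ is archimedean, and the maximum norm otherwise. For distinct points $z,z'$ of the projective line over $F$, put
$$\omega_v(z,z')=\log\frac{\|z\|_v\|z'\|_v}{|\det(z,z')|_v}\ge0,\qquad \hat h(z)=\int\log\|z\|_v\,dv.$$
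Then $h\le\hat h\le h+1$, and the product formula gives
\begin{equation}\label{e:pf}
\int\omega_v(z,z')\,dv=\hat h(z)+\hat h(z').
\end{equation}

\begin{lemma}\label{l:cells}
For each $v$ there is a measure $w_v$ on an indexed family of subsets $C$ of the projective line, called cells, each with a depth $\tau(C)\ge0$, such that:
\begin{itemize}
\item the cells containing two distinct points $z,z'$ have measure $\omega_v(z,z')$, and each has depth at most $\omega_v(z,z')$;
\item the cells of depth at most $T$ containing a given point have measure $O(T+\one_{v\mid\infty})$.
\end{itemize}
\end{lemma}

\begin{proof}
If $v$ is finite, then for each $\tau>0$ the relation $\omega_v\ge\tau$ is an equivalence relation. Take its classes as the cells of depth $\tau$, with Lebesgue measure in $\tau$.

If $v$ is archimedean, then $\omega_v(z,z')=-\log\sin(\theta/2)$, where $\theta$ is the angle between $z,z'$ on the Riemann sphere. View this sphere as the boundary of the hyperbolic ball with centre $O$. By Crofton's formula \cite{Sa}, there is a measure on hyperbolic planes for which the planes meeting a segment have measure equal to its length. In polar coordinates it is a constant times $\cosh^2u\,du\,d\sigma$, where $u$ is the distance from $O$ and $\sigma$ is the uniform measure on directions.

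The cell of a plane is the cap which it separates from $O$, and its depth is $\log\cosh u$. The cap has angular radius $\arcsin(1/\cosh u)$, which gives the bound on depths. Its relative area is $O(\cosh^{-2}u)$, which gives the second assertion. Finally, let $a,a'$ lie at distance $L$ from $O$ on the rays to $z,z'$. The planes separating $O$ from both have measure $L-\frac12\mathrm{dist}(a,a')$. This tends to $-\log\sin(\theta/2)$ as $L\to\infty$.
\end{proof}

A \emph{frame} is a tuple of M\"obius maps $m_1,\dots,m_d$ over $F$. Given a frame, define
$$\ell(a)=\sum_j\hat h(m_jf_j(a)),\qquad W=1+\E\ell(x)+\E\ell(y).$$
With $(x',y')$ an independent copy of $(x,y)$, define also
$$H=\E\,h\Big(\frac{D(x,y)D(x',y')}{D(x,y')D(x',y)}\Big).$$
The weights cancel in this ratio. Our second main lemma is the following.

\begin{lemma}\label{l:frame}
There is a frame with $W\ll H$.
\end{lemma}

Its proof needs two auxiliary lemmas. The first rests on the hyperplane case of a theorem of Bombieri and Zannier \cite{BZ} (see also \cite[Section 4.2]{BG}).

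\begin{theorem}\label{t:BZ}
For each $s$ there are $\gamma,B>0$ with the following property. For any non-zero algebraic $\theta_1,\dots,\theta_s$, the equation $\sum\theta_iu_i=1$ has at most $B$ solutions in non-zero algebraic numbers with all $h(u_i)\le\gamma$ and no vanishing subsum.
\end{theorem}

\begin{lemma}\label{l:small}
For each $s$ there are $N,\gamma>0$ with the following property. Suppose that a matrix of rank less than $s$ has at least $N$ rows and columns, and that its entries are non-zero algebraic numbers of height at most $\gamma$. Then some $2\times2$ minor vanishes.
\end{lemma}

\begin{proof}
Some $i\le s$ rows satisfy a linear relation with non-zero coefficients. We show by induction on $i$ that it is enough for such a relation to hold on a sufficiently large bounded number of columns. The case $i=1$ cannot occur, and $i=2$ is immediate. For $i\ge3$, divide the relation by one of its terms. If two columns give the same solution of the resulting equation, then a minor vanishes. Otherwise Theorem \ref{t:BZ} gives a vanishing subsum in all but boundedly many columns. One subsum occurs in a proportion $2^{-i}$ of these, and we apply induction to it.
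\end{proof}

\begin{lemma}\label{l:rigid}
Let $P$ be as in Definition \ref{d:system}, with forms defined over $\overline\Q$. Let $x_1,\dots,x_N,y_1,\dots,y_N\in\overline\Q^{\,e}$ satisfy $P(x_a-y_b)\ne0$ for all $a,b$, and put
$$c_{ab}=\frac{P(x_a-y_b)P(x_1-y_1)}{P(x_a-y_1)P(x_1-y_b)}.$$
Assume that no non-zero polynomial of degree at most $d^3$ vanishes at all the $x_a$, or at all the $y_b$. Then for each $j$, any cross ratio $\xi$ of four distinct numbers among the $f_j(x_a),f_j(y_b)$ satisfies
$$h(\xi)\ll_N1+\sum_{a,b}h(c_{ab}).$$
\end{lemma}

\begin{proof}
We first show that $c=(c_{ab})$ leaves only finitely many possibilities for $\xi$, even when the forms are allowed to vary.

Let $V$ be the span of the polynomials $u(x)=P(x-\cdot)$. Let $u^*(y)\in V^*$ be evaluation at $y$. The space $V$ is closed under differentiation. As the $f_j$ span, no non-zero directional derivative annihilates $P$, so $V$ contains all polynomials of degree at most one. Hence $y\mapsto[u^*(y)]$ identifies affine $e$-space with an open subset of a projective variety $S^*$. By symmetry, $x\mapsto[u(x)]$ identifies it with an open subset of a variety $S$. Both varieties have degree at most $d^2$, so as sets they are cut out by forms of degree at most $d^2$.

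Take a second configuration, marked by tildes, which satisfies the hypotheses and has the same $c$. The $u(x_a)$ span $V$ and the $u^*(y_b)$ span $V^*$, and likewise with tildes. Up to scaling rows and columns, we have two rank factorizations of one matrix. So there is an isomorphism $T:V\to\tilde V$ taking $[u(x_a)]$ to $[\tilde u(\tilde x_a)]$, whose inverse transpose takes $[u^*(y_b)]$ to $[\tilde u^*(\tilde y_b)]$.

Each of our equations for $\tilde S$, composed with $Tu$, has degree at most $d^3$ and vanishes at the $x_a$. It therefore vanishes identically. By symmetry $T(S)=\tilde S$, and the same holds for the dual varieties. We obtain birational maps $\phi,\psi$ of affine space, regular at the $x_a$ and the $y_b$ respectively, with $\phi(x_a)=\tilde x_a$ and $\psi(y_b)=\tilde y_b$. On the open sets where they are isomorphisms,
$$P(x-y)=0\iff\tilde P(\phi(x)-\psi(y))=0.$$
Comparing irreducible components, we find for each $j$ an index $i$ such that $f_j(x)=f_j(y)$ is equivalent to $\tilde f_i(\phi(x))=\tilde f_i(\psi(y))$. Thus $\tilde f_i\circ\phi=m\circ f_j$ and $\tilde f_i\circ\psi=m\circ f_j$ for a single generically injective rational function $m$. This is a M\"obius map. So the two configurations have the same finite set of cross ratios $\xi$.

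By Chevalley's theorem the possible pairs $(c,\xi)$ form a constructible set over $\Q$. Write it as a finite union of sets given by equations and inequations. The fibres over $c$ are finite. So at each of its points, one of the defining equations specializes to a non-zero polynomial in the last variable which vanishes at $\xi$. The coefficients of this polynomial have height $O_N(1+\sum h(c_{ab}))$, and hence so do its roots.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:frame}]
Let $N$ be large in terms of $d$. Draw $x_1,\dots,x_N$ from $\mu$ and $y_1,\dots,y_N$ from $\nu$, independently. Form the $c_{ab}$ from their positions and put $\Sigma=\sum h(c_{ab})$. Then $\E\Sigma\le N^2H$.

The matrix $(c_{ab})$ has rank at most $\binom{d+2}2$. Different translates of $P$ are not proportional. So by Lemma \ref{l:spread}, with probability $1-o(1)$ no $2\times2$ minor vanishes. Lemma \ref{l:small} gives $H\gg1$.

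Fix $x_1,x_2,x_3$ on which every $f_j$ is injective and for which $\E(\Sigma\mid x_1,x_2,x_3)\le2N^2H$. Let $m_j$ send their $f_j$-values to $0,1,\infty$. Now fix also any value of $x_4$. The hypothesis of Lemma \ref{l:rigid} still holds with probability $1-o(1)$. Indeed, by Lemma \ref{l:spread} each further point lowers the dimension of the space of vanishing polynomials with probability $1-o(1)$, until that space is zero. Hence
$$\ell(x_4)\ll1+\E(\Sigma\mid x_1,x_2,x_3,x_4).$$
The same holds with $y_1$ in place of $x_4$. Averaging gives $W\ll1+H\ll H$.
\end{proof}

\section{Proofs of the theorems in Sections 1 and 2}

In this section we take Theorem \ref{t:key} for granted.

Suppose that distinct elements of $X$, and of $Y$, carry distinct data. Then every level set of $D(x,\cdot)$ or $D(\cdot,y)$ is a block. For $e=1$ this holds because the position determines the weight on a level set. For $e=2$ it holds because a curve $P=c\ne0$ contains no line. If each of these functions takes at most $m$ values, then the system is $(k,\eta_d)$-rich with $k=\lceil\eta_d\min\{|X|,|Y|\}/(2m)\rceil$. Therefore
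\begin{equation}\label{e:values}
m\ge\min\{|X|,|Y|\}/\EE(|X||Y|).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:expander}]
Choose $B'\subset B$ with $|B'|\ge|B|/2$ in an open half-plane bounded by a line through $0$. Take $P(z)=z$, and let $X,Y$ be copies of $A\times B'$. Give $(a,b)$ the weight $a$, the position $b$ in $X$, and the position $-b$ in $Y$. Apply \eqref{e:values} with $m=|A(B+B)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dist}]
Factor $P=f_1\cdots f_d$. Suppose that a line $f_j=\mathrm{const}$ contains $n/(2d)$ points of $B$. If some $a\in A$ is off this line, then $P(a-\cdot)$ is non-constant on it, and we get $n/(2d^2)$ values. Otherwise $A$ lies on the line, some point of $B$ does not, and we exchange the roles.

If there is no such line, at least half of the pairs have $P(a-b)\ne0$. For each $j$, colour the values of $f_j$ red or blue at random. Let $X$ be the points of $A$ with all values red, and $Y$ the points of $B$ with all values blue. For some colouring $|X||Y|\ge4^{-d}n^2/2$. Apply \eqref{e:values}.
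\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lp}]
We may assume that $n$ is even. Halve the set by each coordinate, breaking ties arbitrarily. Two opposite parts $A,B$ have the same size, at least $n/4$. On $A-B$ the $p$-th power of the norm agrees with one of the forms $\pm x_1^p\pm x_2^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dot}]
Discard the origin. After linear changes of coordinates, the form is
$$a_2b_1-a_1b_2=a_1b_1(a_2/a_1-b_2/b_1),$$
and all first coordinates are non-zero. If a line through the origin contains half of $B$, we argue as for Theorem \ref{t:dist}. Otherwise colour the slopes at random. We get a system with $e=d=1$ and $|X|,|Y|\gg n$, whose positions are the slopes and whose weights are the first coordinates. Apply \eqref{e:values}.
\end{proof}

We turn to sums and ratios. Let $A,B\subset\C\setminus\{0\}$ have $n$ elements each. Let $x\in A$ and $y\in B$ be independent and uniform, put $\lambda=y/x$, and write $A_\lambda=A\cap\lambda^{-1}B$. Given $\lambda$, the variable $x$ is uniform on $A_\lambda$. We need a random weight which absorbs these fibres. Shannon entropy is denoted by $\Ent$.

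\begin{lemma}\label{l:absorb}
For each positive integer $q$ there is a random variable $g$, independent of $(x,y)$, with
$$\Ent(gx\mid\lambda)-\Ent(g)\le\frac{2\log n}q.$$
It is a product of fewer than $q^q$ independent variables, each uniform on a subset of $A$.
\end{lemma}

\begin{proof}
Take independent copies $(x_i,y_i,\lambda_i)$, and put $U_m=x_1\cdots x_m$ and $V_m=y_1\cdots y_m$. For any $Z$ independent of the $x_i$, the function $m\mapsto\Ent(U_mZ)$ is concave \cite{KV}. Indeed, its increments are the mutual informations of $x_1$ and $U_mZ$, which do not increase with $m$. In particular $\Ent(U_m)/m$ is non-increasing and lies in $[0,\log n]$. So some $m\in\{1,q,\dots,q^{q-1}\}$ satisfies
$$\Ent(U_{qm})/q\ge\Ent(U_m)-(m/q)\log n.$$
By concavity,
$$\Ent(U_m/V_m)-\Ent(V_m)\ge\frac{\Ent(U_{qm}/V_m)-\Ent(V_m)}q\ge\Ent(U_m)-\frac{2m\log n}q.$$
Consequently
$$\Ent(U_m\mid\lambda_1,\dots,\lambda_m)\le\Ent(U_m\mid U_m/V_m)\le\frac{2m\log n}q.$$
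By telescoping, some $0\le i<m$ has
$$\Ent(U_{i+1}\mid\lambda_1,\dots,\lambda_{i+1})-\Ent(U_i\mid\lambda_1,\dots,\lambda_i)\le\frac{2\log n}q.$$
Let $g$ be $U_i$ conditioned on suitable values of $\lambda_1,\dots,\lambda_i$.
\end{proof}

\begin{lemma}\label{l:fibres}
There is an absolute constant $c>0$ with the following property. If $0\notin A+B$ and $n$ is large in terms of $\epsilon>0$, then
$$\Pb\big(|A_\lambda|\le n^{\epsilon-1}|A+B|\big)\ge c.$$
\end{lemma}

\begin{proof}
Take $c=\eta_1/4$ and suppose that the bound fails. Take $g$ from Lemma \ref{l:absorb}, with $q$ large in terms of $\epsilon$. Put $S=x+y$, $Z=gS$ and $u=\frac\epsilon{10}\log n$.

For random variables $U,V$, let $\iota(U\mid V)$ be minus the logarithm of the conditional probability of the observed value of $U$, given that of $V$. By Markov's inequality,
\begin{equation}\label{e:markov}
\Pb\big(\iota(U\mid V,V')>\iota(U\mid V)+s\big)\le\exp(-s)\qquad(s>0).
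\end{equation}
Note that $\iota(\lambda\mid S,Z)=\iota(\lambda\mid S)$. So with probability $1-o(1)$,
$$\iota(S)\le\log|A+B|+u,\qquad \iota(\lambda\mid S)\le\iota(\lambda\mid Z)+u,$$
$$\max\{\iota(Z\mid x),\iota(Z\mid y)\}\le\iota(Z)+u.$$
The variable $\iota(Z\mid\lambda)-\iota(g)=\iota(Z\mid\lambda)-\iota(Z\mid\lambda,x)$ has mean at most $(2/q)\log n$. By \eqref{e:markov}, its negative part has mean at most $1$. So it is at most $u$ with probability at least $1-c$.

Suppose that all these inequalities hold, and that $|A_\lambda|>n^{\epsilon-1}|A+B|$. The pair $(S,\lambda)$ determines $(x,y)$, so $\iota(\lambda\mid S)=2\log n-\iota(S)$. Also $\iota(\lambda)=2\log n-\log|A_\lambda|$. Thus
$$\iota(Z)=\iota(Z\mid\lambda)+\iota(\lambda)-\iota(\lambda\mid Z)\le\iota(g)+\log\frac{|A+B|}{|A_\lambda|}+3u.$$
It follows that
\begin{equation}\label{e:rich}
\iota(y\mid x,Z)=\log n+\iota(g)-\iota(Z\mid x)\ge\tfrac\epsilon2\log n,
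\end{equation}
and likewise with $x,y$ exchanged. Both bounds hold together with probability at least $1-2c-o(1)$.

Realize $g$ as a function on a uniform probability space $\Omega$ with $|\Omega|\le n^{q^q}$. Form the system $X=A\times\Omega$, $Y=B\times\Omega$ with $P(z)=z$, positions $x$ and $-y$, and weights $g$. Fix an element of $X$ and a level set $L\subset Y$ of $D$. Divide $L$ into classes by position. Inequality \eqref{e:rich} says that the observed class has at most $n^{-\epsilon/2}|L|$ elements.

Put $k=\lceil n^{\epsilon/4}\rceil$. For as long as possible, remove from $L$ a block of $k$ elements from different classes. Make the rest into singletons. Fewer than $k$ classes are left, so only $o(|L|)$ of the singletons satisfy \eqref{e:rich}. Do the same on the other side. The system is then $(k,\eta_1)$-rich, while $\log(|X||Y|)=O_\epsilon(\log k)$. This contradicts Theorem \ref{t:key}.
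\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ratio}]
By passing to subsets of size $\lfloor n/2\rfloor$, we may assume that $0\notin A+B$. The $cn^2$ pairs given by Lemma \ref{l:fibres} have at least $cn^{3-\epsilon}/|A+B|$ different ratios.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:product}]
We may assume that $A$ consists of $n$ positive numbers. Write $|A+A|=Kn$ and $|AA|=Ln$, and let $\lesssim$ hide factors $n^{o(1)}$. We must show that $KL\gtrsim n^{9/13}$, so assume $L\le n^{9/13}$.

The Katz--Koester inclusion $A\cdot A_\lambda\subset AA\cap\lambda^{-1}AA$ (cf.\ \cite{KK}) gives $\sum_\lambda|A\cdot A_\lambda|\le L^2n^2$. By Lemma \ref{l:fibres}, the fibres with $|A_\lambda|\lesssim K$ have total size at least $cn^2$. So one of them, say $V$, satisfies
\begin{equation}\label{e:V}
|V|\lesssim K,\qquad J:=|AV|/n\ll L^2|V|/n.
\end{equation}

Consider the bipartite graph between $A$ and $AV$ which joins $a$ to $av$ for each $v\in V$. Repeatedly delete vertices of $AV$ of degree below $|V|/(8J)$, and vertices of $A$ of degree below $3|V|/4$. Deletions of the first kind destroy at most $n|V|/8$ edges, so at most $n/2$ vertices of $A$ are deleted. Let $A'\subset A$ and $Q\subset AV$ be what remains. Then
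$$\one_Q\le\frac{8J}{|V|}\sum_{v\in V}\one_{vA'}.$$

Write $Q_\lambda=Q\cap\lambda^{-1}Q$ and $E(Q)=\sum_\lambda|Q_\lambda|^2$, and likewise for $A'$. The fourth root of the multiplicative energy $E$ extends to a dilation-invariant norm on functions, which is monotone on non-negative functions. Hence $E(Q)\le(8J)^4E(A')$. By Cauchy--Schwarz, $E(A')\gg n^3/L$. Dyadic pigeonholing and Markov's inequality give a number $s$ and a set $\Lambda$ with
$$|\Lambda|s^2\gtrsim n^3/L,\qquad s\le|A'_\lambda|<2s,\qquad|Q_\lambda|\lesssim J^2s\qquad(\lambda\in\Lambda).$$
Since $|\Lambda|s\le n^2$ and $s\le n$, both $s$ and $|\Lambda|$ are $\gtrsim n/L\ge n^{4/13}$.

Fix $\epsilon>0$ and put $M=\max\{2,\lfloor n^{-\epsilon}(|V|/J^4)^{1/5}\rfloor\}$, so that $M\le n^{1/5}$. Form $\lfloor|\Lambda|/M\rfloor$ disjoint groups of $M$ consecutive elements of $\Lambda$. For $\lambda_1\ne\lambda_2$ in one group, consider the points
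$$a_1(1,\lambda_1)+a_2(1,\lambda_2),\qquad a_i\in A'_{\lambda_i}.$$
There are at least $s^2$ of them, and they lie in $(A+A)^2$. Their slopes lie between $\lambda_1$ and $\lambda_2$, so different groups give different points.

We claim that only $o(s^2)$ of these points also arise from another pair $\{\lambda_3,\lambda_4\}$ of the group. We may assume that $M>2$, and label the pair so that $\lambda_4\notin\{\lambda_1,\lambda_2\}$. Then
$$(\lambda_1-\lambda_4)a_1+(\lambda_2-\lambda_4)a_2\in T:=\bigcup_{\lambda_3}(\lambda_3-\lambda_4)A'_{\lambda_3},\qquad|T|\le2Ms.$$
Fix $\lambda_4$. For each $a_1$, at least half of the $v\in V$ have $a_1v\in Q_{\lambda_1}$. So each solution $(a_1,a_2)$ gives at least $|V|/2$ incidences between the points $Q_{\lambda_1}\times T$ and the distinct lines
$$z\mapsto(\lambda_1-\lambda_4)z/v+(\lambda_2-\lambda_4)a_2,\qquad v\in V,\ a_2\in A'_{\lambda_2}.$$
Different solutions give different incidences. By the Szemer\'edi--Trotter theorem \cite{ST}, $N$ points and $N'$ lines have $O((NN')^{2/3}+N+N')$ incidences. Summing over $\lambda_4$, the number of solutions is
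$$\lesssim s^2\Big(\Big(\frac{J^4M^5}{|V|}\Big)^{1/3}+\frac{J^2M^2}{|V|}+\frac Ms\Big).$$
Each term in the bracket is at most a fixed negative power of $n$. This proves the claim.

It follows that $K^2n^2\gg M|\Lambda|s^2\gtrsim Mn^3/L$. By \eqref{e:V}, $|V|/J^4\gtrsim n^4/(K^3L^8)$. Together these give $(KL)^{13}\gtrsim n^{9-5\epsilon}$, and $\epsilon$ was arbitrary.
\end{proof}

\section{Proof of Theorem \ref{t:key}}\label{s:last}

We return to the extremal system of Section \ref{s:rich} and fix the frame of Lemma \ref{l:frame}. We will show that $H=o(W)$, which is a contradiction.

Pull the cells of Lemma \ref{l:cells} back to $X\cup Y$ by each map $m_jf_j$, and call the resulting sets cells of type $j$. From now on $w_v$ is the sum of the measures over all types, and $w=\int w_v\,dv$. Let $\omega_v(x,y)$ be the $w_v$-measure of the cells containing $x$ and $y$. By \eqref{e:pf},
$$\int\omega_v(x,y)\,dv=\ell(x)+\ell(y).$$
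For random variables $Z_v$ indexed by places, write $\|Z\|=\int\E|Z_v|\,dv$.

Let $\alpha\ll k^{-1/2}$ be the largest $\mu$- or $\nu$-measure of a level set of an $f_j$. If a cell of type $j$ has $\mu(C)>2\alpha$, then at least half of the pairs in $C\cap X$ have different values of $f_j$. So \eqref{e:pf} gives
\begin{equation}\label{e:mass}
\int\mu(C)\nu(C)\,dw\le W,\qquad\int_{\mu(C)>2\alpha}\mu(C)^2\,dw\le4W.
\end{equation}

The sum $\omega_v(x,y)+\log|D(x,y)|_v$ is a function of $x$ plus a function of $y$. Hence there is a function $G_v$ on $Y$, with median zero, such that
$$U_v:=\omega_v(x,y)+G_v(y)$$
depends only on $x$ and the block $Y(x,y)$. If $y'$ is drawn from $\beta$, then $\E|G_v(y)-G_v(y')|\le2\E\omega_v$. The Expansion lemma gives
\begin{equation}\label{e:G}
\|G\|+\|U\|\ll t^2W.
\end{equation}

Call a cell $C$ at $v$ \emph{shallow} if $\tau(C)\le2|U_v|$. This depends only on $x$ and $Y(x,y)$. Put
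$$C^-=\{y\in C\cap Y:|G_v(y)|>\tau(C)/2\}.$$
If $x,y\in C$, then $\omega_v(x,y)\ge\tau(C)$. Therefore
\begin{equation}\label{e:deep}
\beta(C)=\beta(C^-)\quad\text{whenever $x\in C$ and $C$ is not shallow.}
\end{equation}
By Lemma \ref{l:cells} and \eqref{e:G},
\begin{equation}\label{e:shallow}
\E\int_{\rm shallow}\one_C(x)\,dw\ll t^2W,\qquad\int\nu(C^-)\,dw\ll t^2W.
\end{equation}

Call $C$ \emph{large} if $\mu(C)$ and $\nu(C)$ are both at least $k^{-1/8}$, and \emph{small} otherwise.

\begin{lemma}\label{l:smallcells}
We have $\int_{\rm small}\mu(C)\nu(C)\,dw\ll t^{-11}W$.
\end{lemma}

\begin{proof}
Apply \eqref{e:max} to $X\cap C$ and $Y\cap C$, and integrate over $C$. It suffices to show that the right side is $O(t^2W)$, because $\log(1/\mu(C)\nu(C))\ge t^{14}/8$ for small cells.

The term $\rho-r$ contributes $\E(\ell(x)+\ell(y))(\rho-r)$, which is at most $W$ by Lemma \ref{l:degree}. The two remaining terms are symmetric. With $\psi(u)=u\log(1/u)$, the first is
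$$\int\E\,\one_C(x)\psi(\beta(C))\,dw.$$
Shallow cells contribute $O(t^2W)$, by \eqref{e:shallow}. By \eqref{e:deep} and Jensen's inequality, the others contribute at most $\int\mu(C)\psi(\nu(C^-))\,dw$.

If $\mu(C)\le2\alpha$, the integrand is at most $2\alpha\nu(C^-)\log|Y|\le\nu(C^-)$. Otherwise we bound it by $\mu(C)^2+\nu(C^-)$, using $\psi(u)^2\le u$. Now apply \eqref{e:mass} and \eqref{e:shallow}.
\end{proof}

Let $\mu_y$ be the law of $x$ conditioned on $y$ and $R$.

\begin{lemma}\label{l:equi}
We have
$$\E\,\one_R\int_{\rm large}(\beta(C)-\mu(C))^2dw+\E\int_{\rm large}(\mu_y(C)-\mu(C))^2dw\ll t^{-11}W.$$
\end{lemma}

\begin{proof}
Let $\sigma$ be a probability measure on $Y$ which gives mass $O(k^{-1/2})$ to each level set of each $f_j$. Let $Q_j$ be the bilinear form on measures whose kernel is $\hat h(m_jf_j(a))+\hat h(m_jf_j(b))$ if $f_j(a)\ne f_j(b)$, and zero otherwise. Heights are non-negative, and $f_j(X)$ is disjoint from $f_j(Y)$. So
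$$Q_j(\sigma,\sigma)+Q_j(\mu,\mu)\le2Q_j(\sigma,\mu).$$
By \eqref{e:pf},
$$\sum_jQ_j(\sigma,\mu)=\int\sigma(C)\mu(C)\,dw,\qquad\sum_jQ_j(\sigma,\sigma)\ge\int_{\rm large}\big(\sigma(C)^2-O(k^{-1/2})\big)dw,$$
and the last bound also holds for $\mu$. The large cells have measure at most $k^{1/4}W$, by \eqref{e:mass}. Therefore
$$\int_{\rm large}(\sigma(C)-\mu(C))^2dw\le2\int_{\rm small}\sigma(C)\mu(C)\,dw+O(k^{-1/4}W).$$
On $R$ we may take $\sigma=\beta$. As $\E(\one_R\beta)\le\nu$, Lemma \ref{l:smallcells} bounds the first term of the lemma. For the second term, note that $\mu_y\le2\mu$ by Lemma \ref{l:degree}. Exchange $X$ and $Y$ in the last display, and use it to compare both $\mu_y$ and $\mu$ with $\nu$.
\end{proof}

Call $C$ \emph{heavy} if it is large and $\mu(C)\ge t^{-5}$. By \eqref{e:mass},
\begin{equation}\label{e:heavy}
\int_{\rm heavy}(\mu(C)+\nu(C))\,dw\ll t^5W,\qquad w({\rm heavy})\ll t^{10}W.
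\end{equation}
Let $\zeta_v(x,y)$ be the $w_v$-measure of the cells which contain $x,y$ and are not heavy.

\begin{lemma}\label{l:light}
We have $\|\one_R\zeta\|\ll t^{-3}W$.
\end{lemma}

\begin{proof}
We must integrate $\E\,\one_R\one_C(x)\beta(C)$ over the cells which are not heavy. Small cells are covered by Lemma \ref{l:smallcells}. So let $C$ be large, with $\mu(C)<t^{-5}$.

If $\beta(C)\ge2t^{-5}$, then $\beta(C)\le2t^5(\beta(C)-\mu(C))^2$. This case contributes $O(t^{-6}W)$, by Lemma \ref{l:equi}. Shallow cells with $\beta(C)<2t^{-5}$ contribute $O(t^{-3}W)$, by \eqref{e:shallow}. By \eqref{e:deep}, the remaining case contributes at most $t^{-5}\int\nu(C^-)\,dw\ll t^{-3}W$.
\end{proof}

We now centre the heavy part of the overlap. Define
\begin{align*}
\kappa_v&=\int_{\rm heavy}(\one_C(x)-\mu(C))(\one_C(y)-\mu(C))\,dw_v,\\
a_v(z)&=\int_{\rm heavy}\mu(C)\big(\one_C(z)-\tfrac12\mu(C)\big)dw_v,\\
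b_v&=\omega_v(x,y)-a_v(x)-a_v(y)=\kappa_v+\zeta_v,\\
\Gamma_v&=G_v(y)+a_v(y).
\end{align*}
By \eqref{e:mass} and \eqref{e:G}, we have $\|a(x)\|+\|a(y)\|+\|b\|\ll W$ and $\|\Gamma\|\ll t^2W$. Functions of $x$ alone or of $y$ alone cancel in the ratio defining $H$, so
$$H\le2\|b\|.$$
The quantity $\int|b_v|\,dv$ is at most a non-negative function of $x$ plus one of $y$, each of mean $O(W)$. Lemma \ref{l:degree} therefore gives $\|\one_{R^c}b\|=o(W)$. It remains to show that $\|\one_Rb\|=o(W)$.

Let $s_v$ be the $w_v$-measure of the heavy cells. Then $|\kappa_v|\le s_v$, and $\int s_v\,dv\ll t^{10}W$ by \eqref{e:heavy}. Put
$$\varphi_v(u)=\int_0^u\frac{\one_{|z|\le3t^5s_v}}{t^{-10}s_v+|z|}\,dz,$$
with $\varphi_v=0$ if $s_v=0$. This function is non-decreasing and is $O(\log t)$.

Both $R$ and $\Gamma_v+b_v=U_v-a_v(x)$ depend only on $x$ and $Y(x,y)$. We average over $y$ in the block, and then use Cauchy--Schwarz, Lemma \ref{l:equi} and \eqref{e:heavy}. This gives
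\begin{align*}
\Big|\int\E\,\one_R\kappa_v\varphi_v(\Gamma_v+b_v)\,dv\Big|
&\ll\log t\int_{\rm heavy}\E\,\one_R|\one_C(x)-\mu(C)|\,|\beta(C)-\mu(C)|\,dw\\
&\ll(t^5W)^{1/2}(t^{-11}W)^{1/2}\log t=t^{-3}W\log t.
\end{align*}
On the other hand, $\Gamma_v$ depends only on $y$. Averaging over $x$ with law $\mu_y$ gives, in the same way,
$$\Big|\int\E\,\one_R\kappa_v\varphi_v(\Gamma_v)\,dv\Big|\ll t^{-3}W\log t.$$
Subtract the two estimates, and replace $\kappa_v$ by $b_v$ using Lemma \ref{l:light}. We obtain
\begin{equation}\label{e:final}
\int\E\,\one_R\,b_v\big(\varphi_v(\Gamma_v+b_v)-\varphi_v(\Gamma_v)\big)dv\ll t^{-3}W\log t.
\end{equation}
The integrand is non-negative.

If $s_v>0$, $|\Gamma_v|\le t^5s_v$ and $\zeta_v\le s_v$, then $|b_v|\le2s_v$, and so
$$b_v\big(\varphi_v(\Gamma_v+b_v)-\varphi_v(\Gamma_v)\big)\ge\frac{b_v^2}{t^{-10}s_v+|\Gamma_v|+|b_v|}.$$
The denominator has norm $O(t^2W)$. By Cauchy--Schwarz and \eqref{e:final}, this case contributes
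$$O\big((t^{-3}W\log t)^{1/2}(t^2W)^{1/2}\big)=o(W)$$
to $\|\one_Rb\|$. In all other cases $|b_v|\le t^{-5}|\Gamma_v|+2\zeta_v$, and the contribution is $O(t^{-3}W)$.

Thus $H=o(W)$. This contradicts Lemma \ref{l:frame} and proves Theorem \ref{t:key}. \qed

\end{document}
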